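\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\UAut}{\operatorname{UAut}}
\newcommand{\IA}{\operatorname{IA}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\ad}{\operatorname{ad}}
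\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\Gt}{\widetilde G}

\title[The relation module beyond the Lazard range]{Automorphisms of modular
group algebras and the relation module beyond the Lazard range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $H$ a finite $p$-group. The automorphisms of
$\Fp H$ act on the relation module $V=\HH_2(H,\Fp)$. Tuzzolo showed that for
$H$ of exponent $p$ and class at most $p-2$ they act as automorphisms of $H$
do. We prove this for all groups of exponent $p$, with no bound on the class,
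and also for all faithful split extensions of an elementary abelian group.
Central Frattini extensions of these groups are therefore classified by their
small group rings. More generally, if $H$ has a self-centralizing elementary
abelian normal subgroup, then every automorphism of $\Fp H$ acts on $V$ as a
group automorphism up to one explicit Bockstein term. The result is sharp in
the exponent and in the homological degree: for every odd $p$ it fails for a
group of class $2$ and exponent $p^2$, and it does not extend to degree $3$ for
the extraspecial group of order $p^3$ and exponent $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The cohomology of a finite $p$-group $H$ with coefficients in $\Fp$ can be
computed from the algebra $\Fp H$, so all the automorphisms of this algebra act
on it. Do they achieve anything that the automorphisms of $H$ cannot? In degree
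$2$, where cohomology classifies central extensions, the question is closely
tied to the \emph{modular isomorphism problem}, which asks whether $\Fp H$
determines $H$. That problem has a negative answer for $p=2$ \cite{GLMdR22};
see \cite{Mar22} for its history.

The connection was made precise by Hertweck and Soriano \cite{HS07}. The
extensions $1\to A\to G\to H\to1$ with $A$ central, elementary abelian and
contained in $\Phi(G)$ are the \emph{central Frattini extensions} of $H$. They
are the quotients of a universal one, $1\to V\to E\to H\to1$, whose kernel
$V\cong\HH_2(H,\Fp)$ is the \emph{relation module}. There is an action
$\rho:\Aut(\Fp H)\to GL(V)$. The orbits of $\Aut(H)$ on the subspaces of $V$
classify the extensions, and the orbits of $\Aut(\Fp H)$ classify their
\emph{small group rings} $s(G,A)=\Fp G/\I(\Fp A)\I(\Fp G)$. A small group ring
is always considered together with its ideal $\{A-1\}\cong A$. For the dihedral
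base of order $8$ the two classifications differ \cite[Ex.~6.3]{HS07}.

Let $\UAut(\Fp H)$ be the group of automorphisms that are trivial on
$\I/\I^2\cong H/\Phi(H)$, and let $U(H)$ be its image in $GL(V)$. For $p$ odd
and $H$ of exponent $p$ and class at most $p-2$, Tuzzolo
\cite[Thm.~A]{Tuz26a} proved that $U(H)$ comes from automorphisms of $H$, and
computed it from the derivations of the Lazard Lie algebra. When that Lie
algebra is graded he also obtained the \emph{Levi factorization}
$\Aut(\Fp H)=\Aut(H)\cdot\UAut(\Fp H)$, and hence the equality of the two
classifications. In the sequel \cite{Tuz26b} he proved the Levi factorization
for a family that includes all groups of exponent $p$ and class less than $p$,
and used these results to show that the groups in that family are determined by
their group algebras. The proofs take logarithms in a truncated algebra, and
they stop where $p$ enters the denominators. Class $p-1$ is posed as an open
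case in \cite[Problem~6.2]{Tuz26a}.

\subsection*{The main theorem}
We show that no bound on the class is needed. Write $\IA(H)$ for the group of
automorphisms of $H$ that are trivial on $H/\Phi(H)$.

\begin{introthm}\label{thmA}
Let $p$ be odd and $H$ a finite $p$-group. Suppose that $H$ has exponent $p$,
or that $H=T\rtimes Q$ with $T$ elementary abelian and $Q$ acting faithfully
on $T$. Then:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item for every $\alpha\in\Aut(\Fp H)$ there is $\beta\in\Aut(H)$ which acts
as $\alpha$ does on both $H/\Phi(H)$ and $V$;
\item the Levi factorization holds, and $U(H)=\rho(\IA(H))$;
\item central Frattini extensions of $H$ with isomorphic small group rings are
isomorphic.
\end{enumerate}
\end{introthm}

The second family contains the unitriangular groups of every size over the
finite fields of characteristic $p$, the Sylow $p$-subgroups of the symmetric
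groups $S_{p^n}$, and all regular wreath products $C_p\wr Q$.

Both cases are deduced from one formula. For $\xi\in\HH^2(H,\Fp)=V^*$ let
$1\to\langle v\rangle\to H_\xi\to H\to1$ be the corresponding extension, and
let $\tilde h\in H_\xi$ denote a lift of $h\in H$. Let $\fb$ be the Bockstein,
normalized so that $\fb(\chi)$ is the class of the pullback of
$\Z/p^2\to\Fp$ along $\chi:H\to\Fp$. The \emph{commutator sector} of $V$ is
$C(V)=V\cap[E,E]$.

\begin{introthm}\label{thmB}
Let $p$ be odd, and let $H$ be a finite $p$-group with an elementary abelian
normal subgroup $T$ such that $C_H(T)=T$. For every $\alpha\in\Aut(\Fp H)$
there are $\beta\in\Aut(H)$ and $y\in H$ with $[y,H]\le T$ such that
$\alpha^*=\beta^*$ on $\HH^1(H,\Fp)$ and
\begin{equation}\label{eq:main}
\alpha^*\xi=\beta^*\bigl(\xi-\fb(\chi_{\xi,y})\bigr)
\qquad\text{for all }\xi\in\HH^2(H,\Fp),
\end{equation}
where $\chi_{\xi,y}:H\to\Fp$ is the homomorphism defined by
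$[\tilde y,\tilde h]^p=v^{\chi_{\xi,y}(h)}$. In particular $\alpha$ and $\beta$
agree on $H/\Phi(H)$ and on $C(V)$.
\end{introthm}

The proof works with gradings in place of logarithms. Over
$k=\overline{\mathbb F}_p$ we replace the group basis $\alpha(H)$, step by
step, by bases that are homogeneous for the gradings of $kH$ by larger and
larger quotients $H/N$, without changing the induced maps on $\HH^1$ and
$\HH^2$. One step passes from $N$ to the centralizer of an element $e$ of order
$p$ in the second centre of $N$. The derivations of $kN$ that move the grading
defined by $e$ are so small, modulo inner ones, that they can be exponentiated,
whatever the class of $N$ (Lemma~\ref{lem:small}). This brings the new basis
into a group of units which retracts onto the homogeneous units
(Proposition~\ref{prop:retract}), and the kernel of the retraction is invisible
in degree $2$. When $N$ reaches $T$, the only remaining discrepancy is that the
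Frobenius maps of the two bases differ by conjugation by an element $y$. That
element produces the Bockstein term.

Some of these tools have a long history. Gradings are studied as tori of
derivations in \cite{BR23}, for example; moving tori by truncated exponentials
goes back to Winter \cite{Win69}; the density argument in
Proposition~\ref{prop:conj} is modelled on Chevalley's proof of the conjugacy
of Cartan subalgebras \cite{Che41}; and the decomposition \eqref{eq:brauer} is
the one behind the Brauer homomorphism. Retractions of unit groups onto a group
basis are a standard approach to the isomorphism problem
\cite{San89,Mar22}.

\subsection*{Sharpness}
It is natural to hope that Theorem~\ref{thmA} holds for all groups of odd
order, and in all degrees. Neither is true.

\begin{introthm}\label{thmC}
Let $p$ be any odd prime.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(exponent)} There is a group $H$ of order $p^6$, class $2$ and
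exponent $p^2$ with $U(H)\not\le\rho(\Aut(H))$. It has two non-isomorphic
central Frattini extensions of order $p^8$ with isomorphic small group rings.
\item \textup{(commutator sector)} There are a group $H$ of class $2$ and
$\alpha\in\UAut(\Fp H)$ such that no automorphism of $H$ agrees with $\alpha$
on $C(V)$.
\item \textup{(degree)} For $H$ extraspecial of order $p^3$ and exponent $p$,
there is $\alpha\in\UAut(\Fp H)$ such that no automorphism of $H$ agrees with
$\alpha$ on both $\HH^2(H,\Fp)$ and $\HH^3(H,\Fp)$.
\end{enumerate}
\end{introthm}

By (b), the hypothesis on $T$ cannot be removed from Theorem~\ref{thmB}, and by
Remark~\ref{rem:term} the Bockstein term cannot be removed either. The group in
(a) is determined by its group algebra \cite{San89}, so the conclusion of
Theorem~\ref{thmA} does not follow from a positive answer to the isomorphism
problem for the base. The isomorphism in (a) is one of small group rings, and
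we make no claim that the full group algebras are isomorphic.

\subsection*{Conventions}
The prime $p$ is odd and $k=\overline{\mathbb F}_p$. The augmentation of an
algebra $B$ is $\eps$, with kernel $\I(B)$. We put ${}^gh=\Ad(g)h=ghg^{-1}$ and
$[g,h]=ghg^{-1}h^{-1}$ in groups, and $\ad(a)b=[a,b]=ab-ba$ for operators and
non-unit elements of algebras. The preimage in $H_\xi$ of a subgroup $X\le H$
is $X_\xi$. If $x^3=0$ then $\exp(x)=1+x+x^2/2$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Units and cohomology}
Let $H$ and $P$ be finite $p$-groups. A homomorphism $f:P\to1+\I(kH)$ extends
to a map of augmented algebras $kP\to kH$. It therefore induces
$f^*:\HH^i(H,k)\to\HH^i(P,k)$, which does not change when $f$ is conjugated by
a unit. Concretely, a normalized cocycle representing $\xi$ extends
multilinearly to $kH$ and then restricts to a cocycle of the group $1+\I(kH)$.
If $\hat\xi$ is its class, then $f^*\xi$ is the pullback of $\hat\xi$ along
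$f$.

Let $G$ be a central extension of $H$ by an elementary abelian group $A$, with
class $[G]\in\HH^2(H,A)$ and normalized cocycle $c$. Then
$s(G,A)=\Fp H\oplus A$, with product
\[
(a,x)(b,x')=\bigl(ab,\ \eps(a)x'+\eps(b)x+c(a,b)\bigr),
\]
where $c$ is extended bilinearly. Hence $\widehat{[G]}$ is the class of the
central extension $1+\I(k\otimes s(G,A))$ of $1+\I(kH)$ by $A\otimes k$. The
same holds over $\Fp$.

\begin{lemma}\label{lem:pairs}
Let $\Gt$ be a central extension of $P$ by an elementary abelian group
$\widetilde A$, and let $\alpha:\Fp P\to\Fp H$ and $\iota:\widetilde A\to A$ be
isomorphisms. There is an isomorphism $s(\Gt,\widetilde A)\to s(G,A)$ inducing
$\iota$ on the distinguished ideals and $\alpha$ on the quotients if and only
if $\alpha^*[G]=\iota_*[\Gt]$.
\end{lemma}
\begin{proof}
The equality says that some homomorphism $\Gt\to1+\I(s(G,A))$ restricts to
$\iota$ and covers $\alpha|_P$. An isomorphism of small group rings restricts
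to such a homomorphism. Conversely, the linear extension of such a homomorphism
kills $\I(\Fp\widetilde A)\I(\Fp\Gt)$, and the induced map is bijective on the
ideals and on the quotients.
\end{proof}

Pushing out the universal extension $E$ identifies $V^*$ with $\HH^2(H,\Fp)$.
By definition $\rho(\alpha)$ is the restriction to $V$ of a lift of $\alpha$ to
$s(E,V)$ \cite[\S4]{HS07}, \cite[\S2.2]{Tuz26a}. So Lemma~\ref{lem:pairs} gives
$\alpha^*[E]=\rho(\alpha)_*[E]$, that is, \emph{$\alpha^*$ is the transpose of
$\rho(\alpha)$}. A class $\fb(\chi)$, viewed as a functional on $V$, extends to
a homomorphism $E\to\Z/p^2$, and therefore vanishes on $C(V)$.

\begin{lemma}[an invisible ideal]\label{lem:invisible}
Let $W\lhd H$ be such that $W_\xi$ is elementary abelian for every
$\xi\in\HH^2(H,\Fp)$. If two homomorphisms $f,f':P\to1+\I(kH)$ are congruent
modulo the ideal $\fa=\I(kW)\I(kH)$, then $f^*=f'^*$ in degrees $1$ and $2$.
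\end{lemma}
\begin{proof}
Degree $1$ is clear, as $\fa\subseteq\I(kH)^2$. Fix $\xi$. The ideal
$\tilde\fa=\I(kW_\xi)\I(kH_\xi)$ of $kH_\xi$ maps onto $\fa$ and contains
$(v-1)\I(kH_\xi)$. It does not contain $v-1$, since
\[
\I(kW_\xi)kH_\xi/\tilde\fa\ \cong\ \I(kW_\xi)/\I(kW_\xi)^2\ \cong\
W_\xi\otimes k .
\]
So its image in $k\otimes s(H_\xi,\langle v\rangle)$ is an ideal mapping
isomorphically onto $\fa$. Thus $1+\fa$ lifts to a normal subgroup of the
extension defined by $\hat\xi$, and $\hat\xi$ is inflated from
$(1+\I(kH))/(1+\fa)$.
\end{proof}

\subsection{Models}
Let $\varphi$ be the Frobenius map $\sum a_hh\mapsto\sum a_h^ph$ of $kH$. It
has infinite order. For $N\lhd H$ put
\[
\Gamma_N=(1+\I(kN))\cdot(H\times\langle\varphi\rangle)\ \le\
(1+\I(kH))\rtimes\langle\varphi\rangle .
\]
This group acts on $kN$ by semilinear ring automorphisms, and it has
$1+\I(kN)$ as a normal subgroup with quotient
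$H/N\times\langle\varphi\rangle$. Fix an isomorphism $\alpha:\Fp P\to\Fp H$.

\begin{definition}
An \emph{$N$-model} of $\alpha$ is a homomorphism
$f:P\times\langle\varphi\rangle\to\Gamma_N$, compatible with the projections to
$\langle\varphi\rangle$, such that $(f|_P)^*=\alpha^*$ on $\HH^1(H,k)$ and
$\HH^2(H,k)$.
\end{definition}

The map $\alpha$ itself, with $\varphi\mapsto\varphi$, is an $H$-model. A
conjugate of an $N$-model under $1+\I(kN)$ is again an $N$-model. The condition
in degree $1$ shows that $f(P)$ generates $kH$, and since $|P|=|H|$ it is a
basis. Each of its elements lies in one of the subspaces $kN\cdot h$. It
follows that $f(P)$ maps onto $H/N$, and that
\[
M=f(P)\cap kN
\]
is a basis of $kN$ and a normal subgroup of the image of $f$.

\subsection{Quoted results}
We use the following facts about algebraic groups over $k$. A subgroup
generated by images of irreducible varieties, each containing the identity, is
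closed and connected \cite[Prop.~2.2]{Bor91}. The orbits of a unipotent group
on an affine variety are closed \cite[Prop.~4.10]{Bor91}. If $F$ is a
surjective endomorphism of a connected group with finitely many fixed points,
then $g\mapsto g^{-1}F(g)$ is surjective (Lang--Steinberg,
\cite[Thm.~10.1]{Ste68}).

From group theory we need Meier-Wunderli's theorem that a two-generator
metabelian group of exponent $p$ has class at most $p-1$ \cite{MW51}. We also
need the following case of the Hall--Petrescu formula \cite[III.9.4]{Hup67}: if
$\langle a,b\rangle$ has class less than $p$ and its derived subgroup has
exponent dividing $p$, then $(ab)^p=a^pb^p$.

\section{The grading defined by a second central element}\label{sec:grading}

In this section and the next, $N\lhd H$ and $e\in N\setminus Z(N)$ satisfy
\[
e^p=1,\qquad [e,H]\le Z(N).
\]
Then $\kappa(n)=[e,n]$ is an $H$-equivariant homomorphism $N\to Z(N)$. Its
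image $W$ is elementary abelian, and its kernel $N_1=C_N(e)$ is a normal
subgroup of $H$ properly contained in $N$. The algebra $B=kN$ is graded by $W$,
with $B_w$ the span of $\kappa^{-1}(w)$. The component $B_1=kN_1$ contains $e$
and $W$, and $\sigma=\Ad(e)$ acts on $B_w$ as multiplication by $w$.

For $w\ne1$ the space $B_w$ is a free $k\langle w\rangle$-module, so the kernel
of $(w-1)^i$ on it is $(w-1)^{p-i}B_w$. Hence the fixed algebra of $\sigma$ is
\begin{equation}\label{eq:brauer}
B^\sigma=B_1\oplus\ft,\qquad
\ft=(\sigma-1)^{p-1}B=\bigoplus_{w\ne1}(w-1)^{p-1}B_w ,
\end{equation}
and $\ft$ is a nilpotent ideal of $B^\sigma$. The centre is graded; writing
$\fz_w=Z(B)\cap B_w$, we have $Z(B)=\fz_1\oplus\fz$, where
$\fz=\bigoplus_{w\ne1}\fz_w=Z(B)\cap\ft$ is an ideal of $Z(B)$.

Let $\fc\subseteq\I(B)^2$ be the ideal generated by all $ab-ba$. It contains
every $w-1$ and is stable under all derivations. Finally
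$\Der(B)=\bigoplus_w\fg_w$, where $\fg_w$ consists of the derivations that are
homogeneous of degree $w$.

Call $\gamma\in\Aut(B)$ \emph{admissible} if it is trivial on $B/\fc$,
preserves $\fz$, is trivial on $Z(B)/\fz$, and maps $e$ to a conjugate of $e$
under $1+\I(B)$. The admissible automorphisms form a group, which contains the
inner ones.

\subsection{Derivations of nontrivial degree}

\begin{lemma}\label{lem:small}
Let $w\ne1$. Every $\delta\in\fg_w$ can be written as $\ad(b)+\eta$, with
$b\in B_w$ and $\eta\in\fg_w$, in such a way that
$\eta(B)\subseteq(w-1)^{p-2}B$ and $\exp(x\eta)$ is an admissible automorphism
for all $x\in k$. In particular $\delta(B)\subseteq\fc$.
\end{lemma}
\begin{proof}
Put $a=\delta(e)e^{-1}\in B_w$. Then
$0=\delta(e^p)=\sum_{i<p}\sigma^i(a)=(w-1)^{p-1}a$, so $a=(1-w)b$ for some
$b\in B_w$. The derivation $\eta=\delta-\ad(b)$ kills $e$, and therefore
commutes with $\sigma$. Consequently
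\begin{equation}\label{eq:etaB1}
\eta(B_1)\subseteq B_w\cap B^\sigma=(w-1)^{p-1}B_w .
\end{equation}
Let $n\in N$ and $z=\kappa(n)$. Since $\eta(n)\in B_{wz}$,
\[
wz\,\eta(n)=\sigma(\eta(n))=\eta(zn)=\eta(z)n+z\,\eta(n).
\]
Thus $(w-1)z\,\eta(n)=\eta(z)n$, which is killed by $w-1$ by \eqref{eq:etaB1}.
So $(w-1)^2\eta(n)=0$, and $\eta(B)\subseteq(w-1)^{p-2}B$.

Together with $\eta(w)\in(w-1)^{p-1}B$, this shows that $\eta$ maps $(w-1)^iB$
into $(w-1)^{i+p-2}B$. As $3(p-2)\ge p$, we obtain $\eta^3=0$, and
$\eta^i(a')\eta^j(a'')=0$ for all $a',a''\in B$ whenever $i+j\ge3$. By the
Leibniz rule $\exp(x\eta)$ is then an automorphism. It fixes $e$ and is trivial
modulo $\fc$. Moreover $\eta$ preserves $\ft=(\sigma-1)^{p-1}B$ and maps $B_1$
into $\ft$. So $\exp(x\eta)$ preserves $\ft$ and is trivial on $B^\sigma/\ft$,
which gives the conditions on the centre.
\end{proof}

\subsection{Conjugacy of gradings}
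Let $\bar\kappa:B\to W\otimes k$ be the linear extension of $\kappa$. It
vanishes on $1$ and on $\I(B)^2$, and it restricts to a homomorphism on
$1+\I(B)$. We identify $W$ with $W\otimes1$.

\begin{proposition}\label{prop:conj}
Let $M\le1+\I(B)$ be a subgroup which is a basis of $B$. Then
$\bar\kappa(M)\subseteq W$, and there is an admissible $\gamma$ such that
$m\in\gamma(B_{\bar\kappa(m)})$ for all $m\in M$.
\end{proposition}
\begin{proof}
Let $\psi$ be a linear form on $B$ vanishing on $1$ and on $\I(B)^2$. For
$X=N$ or $M$, the rule $D^X_\psi(x)=\psi(x)x$, $x\in X$, defines a
diagonalizable derivation of $B$ with $\eps D^X_\psi=\psi$. For fixed $X$ these
derivations commute. Choose a linear form $\mu$ on $W\otimes k$ which is
injective on $W$, and put
\[
D=D^N_{\mu\bar\kappa},\qquad D'=D^M_{\mu\bar\kappa}.
\]
The eigenspaces of $D$ are the $B_w$, and $[D,\eta]=\mu(w)\eta$ for
$\eta\in\fg_w$, where $\mu(w)=0$ only for $w=1$.

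Let $\fm$ be the space of derivations with image in $\I(B)^2$. Its elements are
nilpotent. By Lemma~\ref{lem:small} it contains $\fg_w$ for $w\ne1$, so
$\fm=\fm_1\oplus\bigoplus_{w\ne1}\fg_w$ with $\fm_1=\fm\cap\fg_1$.

We first show that $\delta=D'-D$ lies in $\fm$. Clearly $\eps\delta=0$. For
every $\psi$, the derivation $[\delta,D^M_\psi]=-[D,D^M_\psi]$ belongs to
$\bigoplus_{w\ne1}\fg_w$ and so has image in $\fc$. Hence
\[
\psi\delta=\eps D^M_\psi\delta=\eps\delta D^M_\psi=0 .
\]
Since $\psi$ is arbitrary, $\delta(B)\subseteq\I(B)^2$.

Let $\cU\le\Aut(B)$ be generated by $\Ad(1+\I(B))$ and the families
$\exp(x\eta)$ of Lemma~\ref{lem:small}. It is a closed connected group of
admissible automorphisms. Being trivial on $B/\fc$, it is unipotent, and its
action by conjugation preserves the affine space $D+\fm$. By
Lemma~\ref{lem:small} there are polynomial curves
$\gamma_1(x),\dots,\gamma_l(x)$ in $\cU$ through the identity whose tangent
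vectors $\eta_1,\dots,\eta_l$ at $x=0$ span $\bigoplus_{w\ne1}\fg_w$; for
$\ad(b)$ we use $\Ad(1+x(b-\eps(b)))$. Consider the morphism
\[
k^l\times\fm_1\longrightarrow D+\fm,\qquad
(x_1,\dots,x_l,\eta)\longmapsto\gamma(D+\eta)\gamma^{-1},\quad
\gamma=\gamma_1(x_1)\cdots\gamma_l(x_l).
\]
The image of its differential at the origin is
$\fm_1+\sum_ik[\eta_i,D]=\fm$. So the morphism is dominant.

Choose a power $q\ge\dim B$ of $p$ such that $\mathbb F_q$ contains the
eigenvalues of $D$ and $D'$. Every $\eta\in\fm_1$ is nilpotent and commutes
with $D$, so $(D+\eta)^q=D$. Thus the $q$-th power map sends a dense subset of
$D+\fm$ into the $\cU$-orbit of $D$. This orbit is closed, so it contains the
$q$-th power of every element of $D+\fm$. In particular
$D'=D'^{\,q}=\gamma D\gamma^{-1}$ for some $\gamma\in\cU$.

Each $m\in M$ is an eigenvector of $D'$. So $\gamma^{-1}(m)$ is an element of
augmentation $1$ in some $B_w$, and
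$\bar\kappa(m)=\bar\kappa(\gamma^{-1}(m))=w$.
\end{proof}

\section{The retraction and the refinement of models}\label{sec:refine}

Proposition~\ref{prop:conj} concerns $kN$ alone, and $\gamma$ need not be
compatible with the action of $H$. We now pass from $kN$ to $kH$. Let $\Delta$
be the subgroup of those $x\in\Gamma_N$ whose action on $B$ commutes with
$\sigma$; equivalently, $[x,e]\in Z(B)$. It contains $H$, $\varphi$ and
$1+\I(B_1)$, hence $\Gamma_{N_1}$.

\begin{lemma}\label{lem:Delta}
Every $N$-model is conjugate under $1+\I(B)$ to one with image in $\Delta$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:conj} to $M=f(P)\cap B$. After composing $f$ and
$\gamma$ with the same inner automorphism we may assume $\gamma(e)=e$. Then
$\gamma$ commutes with $\sigma$, and so
\begin{equation}\label{eq:sigmaM}
\sigma(m)=\gamma(\bar\kappa(m))\,m\qquad(m\in M).
\end{equation}
Let $x$ belong to the image of $f$. It normalizes $M$, and it acts on $Z(B)$
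and on $B/\fc$ as some element of $H\times\langle\varphi\rangle$ does.
Therefore $x$ preserves $W$ and $\fz$, and
$\bar\kappa({}^xm)={}^x\bar\kappa(m)$. In particular $x$ preserves
$\gamma(B_1)$, which is the span of $M\cap\ker\bar\kappa$.

Since $\gamma$ is admissible, $Z(B)=\gamma(\fz_1)\oplus\fz$, and for $w\in W$
the element $\gamma(w)$ is the only element of $Z(B)\cap\gamma(B_1)$ congruent
to $w$ modulo $\fz$. This uniqueness gives ${}^x\gamma(w)=\gamma({}^xw)$. By
\eqref{eq:sigmaM}, $\sigma({}^xm)={}^x\sigma(m)$ for all $m$ in the basis $M$,
so $x\in\Delta$.
\end{proof}

\begin{proposition}[retraction]\label{prop:retract}
There is a normal subgroup $S$ of $\Delta$, contained in $1+\I(kW)\I(B)$, such
that $\Delta=S\rtimes\Gamma_{N_1}$.
\end{proposition}
\begin{proof}
Put $\Delta_0=\Delta\cap(1+\I(B))$, so that $\Delta=\Delta_0\Gamma_{N_1}$. The
map
\[
\partial:\Delta_0\to Z(B)^\times,\qquad \partial(b)=\sigma(b)b^{-1},
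\]
is a homomorphism. By \eqref{eq:brauer} its kernel is $(1+\ft)(1+\I(B_1))$. The
subgroup $1+\ft$ is normal in $\Delta$, because $\ft=(\sigma-1)^{p-1}B$.

For $w\ne1$ let $Y_w=\{b\in B_w:(w-1)^{p-1}b\in Z(B)\}$. For $b\in Y_w$ define
\[
u_b=(w-1)^{p-2}b,\quad c_b=(w-1)^{p-1}b,\quad
z_b=\exp\bigl(-\eps(b)(w-1)^{p-2}\bigr),\quad s_b=(1+u_b)z_b .
\]
The factor $z_b$ lies in $kW$, so it is central in $B$. The map $b\mapsto c_b$
sends $Y_w$ onto $\fz_w$. We have $\sigma(u_b)=u_b+c_b$ and $c_bu_b=0$, whence
$s_b\in\Delta_0$ and $\partial(s_b)=1+c_b$. Let $S$ be generated by $1+\ft$ and
all the $s_b$. Then $S\subseteq1+\I(kW)\I(B)$, since
$s_b\equiv1+(w-1)^{p-2}(b-\eps(b))$ modulo $(w-1)^2B$. The group
$\Gamma_{N_1}$ normalizes $S$, since its elements $x$ satisfy
${}^xY_w=Y_{{}^xw}$ and ${}^xs_b=s_{{}^xb}$.

We make three computations modulo $1+\ft$. They use the fact that a product
with three factors divisible by $(w-1)^{p-2}$ is zero.

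(i) \emph{For $b,b'\in Y_w$ we have $s_bs_{b'}\equiv s_{b+b'}$.} Indeed
$z_bz_{b'}=z_{b+b'}$ and
$(1+u_b)(1+u_{b'})=(1+u_{b+b'})(1+u_bu_{b'})$. Here
$u_bu_{b'}\in(w-1)^{p-1}B_{w^2}\subseteq\ft$, because $2p-4\ge p-1$ and
$w^2\ne1$.

(ii) \emph{If $c_b=0$ then $s_b\equiv1$.} In this case $b\in(w-1)B_w$, so
$z_b=1$ and $u_b\in\ft$.

(iii) \emph{For $b\in Y_w$ and $b'\in Y_{w'}$, the elements $s_b$ and $s_{b'}$
commute modulo $1+\ft$.} Their commutator is
\[
1+(u_bu_{b'}-u_{b'}u_b)(1+u_b)^{-1}(1+u_{b'})^{-1}.
\]
If $w'\in\langle w\rangle$, then $u_bu_{b'}-u_{b'}u_b$ is a multiple of
$c_bb'-b'c_b=0$. Otherwise, expand the second summand as a sum of products of
the factors $u_b$ and $u_{b'}$. Each nonzero product contains $u_b$ once or
twice, so its degree is $w^iw'^j\ne1$ with $i\in\{1,2\}$. The commutator is
also fixed by $\sigma$, being in $\ker\partial$. By \eqref{eq:brauer} it lies
in $1+\ft$.

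By (i)--(iii), $c_b\mapsto s_b$ defines a surjective homomorphism
$\fz=\bigoplus_{w\ne1}\fz_w\to S/(1+\ft)$. Its composite with $\partial$ is the
map $\sum c_w\mapsto\prod(1+c_w)$ from $\fz$ to $1+\fz$. This map is bijective:
the powers $\fz^i$ of the nilpotent ideal $\fz$ are graded, and it induces the
natural isomorphisms $\fz^i/\fz^{i+1}\to(1+\fz^i)/(1+\fz^{i+1})$. Hence
\begin{equation}\label{eq:S}
\partial:S/(1+\ft)\longrightarrow1+\fz\quad\text{is an isomorphism.}
\end{equation}

On $\Gamma_{N_1}\cap\Delta_0=(1+\I(B_1))N$ the map $\partial$ takes values in
$W$, and $W\cap(1+\fz)=1$. So \eqref{eq:S} gives
$S\cap\Gamma_{N_1}\subseteq(1+\ft)\cap(1+\I(B_1))N$. An element of this
intersection is homogeneous and has component $1$ in degree $1$, so it equals
$1$.

Finally let $b\in\Delta_0$. By \eqref{eq:S}, after multiplying $b$ by an
element of $S$ we may assume that $z=\partial(b)$ lies in $\fz_1$. The
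homogeneous components of $\sigma(b)=zb$ read $wb_w=zb_w$. Some $b_w$ has
nonzero augmentation and is thus a unit, so $z=w\in W=\partial(N)$. It follows
that $b\in(\ker\partial)N\subseteq S\Gamma_{N_1}$. Hence
$\Delta=S\Gamma_{N_1}$, and $S$ is normal.
\end{proof}

\begin{theorem}[refinement]\label{thm:refine}
If $\alpha$ has an $N$-model, then it has an $N_1$-model.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:Delta} there is an $N$-model $f$ with image in $\Delta$. Let
$f'$ be its composite with the projection $\Delta\to\Gamma_{N_1}$ along $S$. On
$P$ the maps $f$ and $f'$ are congruent modulo $\I(kW)\I(kH)$. By
Lemma~\ref{lem:invisible} it is enough to show that every $W_\xi$ is elementary
abelian.

For $z\in Z(N)$, the map $n\mapsto[\tilde z,\tilde n]$ is a homomorphism
$N\to\langle v\rangle$, so it kills $[N,N]$. As $W\le Z(N)\cap[N,N]$, the group
$W_\xi$ is abelian. It is generated by $v$ and the elements
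$c=[\tilde e,\tilde n]$, $n\in N$. Now $[c,\tilde e]\in\langle v\rangle$, the
element $c^{-1}\tilde e$ is conjugate to $\tilde e$, and
$\tilde e^{\,p}\in\langle v\rangle$ is central. Therefore
$\tilde e^{\,p}=(c^{-1}\tilde e)^p=c^{-p}\tilde e^{\,p}$, and $c^p=1$.
\end{proof}

\begin{corollary}\label{cor:Tmodel}
If $T\lhd H$ is elementary abelian and $C_H(T)=T$, then $\alpha$ has a
$T$-model.
\end{corollary}
\begin{proof}
Among the normal subgroups $N\ge T$ for which an $N$-model exists, choose a
minimal one. Suppose $N\ne T$. Then $T\cap Z(N)<T$, and we may choose $e\in T$
representing a nontrivial $H$-fixed element of $T/(T\cap Z(N))$.
Theorem~\ref{thm:refine} gives a model for $N_1=C_N(e)$. Since $T\le N_1<N$,
this is a contradiction.
\end{proof}

\section{The abelian step and the main theorems}\label{sec:main}

\subsection{Extending scalars in a normal subgroup}
Let $T\lhd H$ be elementary abelian, written additively, and put $B=kT$ and
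$T_k=T\otimes k$. The linear map $\ell:B\to T_k$, $t\mapsto t\otimes1$, induces
an isomorphism $(1+\I(B))/(1+\I(B)^2)\cong T_k$. Hence
\[
\Gamma_T/(1+\I(B)^2)=\cH\rtimes\langle\varphi\rangle,\qquad
\cH=T_kH,\quad T_k\cap H=T .
\]
Fix $\xi\in\HH^2(H,\Fp)$. For $t,t'\in T$ define $\omega$ and $\lambda$ by
$[\tilde t,\tilde t']=v^{\omega(t,t')}$ and $\tilde t^{\,p}=v^{\lambda(t)}$.
Then $\omega$ is an alternating form and, as $p$ is odd, $\lambda$ is a linear
form. Both are $H$-invariant. We extend them $k$-linearly to $T_k$.

\begin{lemma}\label{lem:Hk}
The restriction of $\hat\xi$ to $(1+\I(B))H$ is inflated from a class
$\xi_k\in\HH^2(\cH,k)$. In the extension defined by $\xi_k$, the preimage of
$T_k$ can be identified with $T_k\times k$ in such a way that
\[
(a,x)(a',x')=\bigl(a+a',\ x+x'+\tfrac12\omega(a,a')
+c_0(\lambda a,\lambda a')\bigr),\qquad
{}^{\tilde h}(a,x)=(ha,\ x+\nu_h(a)).
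\]
Here each $\nu_h$ is $k$-linear, and $c_0$ is a normalized cocycle for a
central extension of $k$ by $k$ in which a lift of $x$ has $p$-th power $x^p$.
\end{lemma}
\begin{proof}
Let $c_1$ be a normalized cocycle for $\Z/p^2\to\Fp$. The extension $T_\xi$ is
determined by $\omega$ and $\lambda$, so we may take it to be $T\times\Fp$ with
the cocycle $\frac12\omega(t,t')+c_1(\lambda t,\lambda t')$. This cocycle is
$H$-invariant. Hence $\tilde h$ acts by $(t,x)\mapsto(ht,x+\nu_h(t))$ with
$\nu_h$ additive; we extend $\nu_h$ to $T_k$.

Let $\lambda_*:B\to kC_p$ be the algebra map induced by $\lambda$. By linear
extension, the preimage of $1+\I(B)$ in
$k\otimes s(H_\xi,\langle v\rangle)$ is $(1+\I(B))\times k$, with cocycle and
action
\[
\tfrac12\omega(\ell b,\ell b')+c_1(\lambda_*b,\lambda_*b'),\qquad
{}^{\tilde h}(b,x)=({}^hb,\ x+\nu_h(\ell b)).
\]
The bilinear extension of $c_1$ describes the extension
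$1+Xk[X]/(X^{p+1})\to1+Xk[X]/(X^p)$, with kernel $1+kX^p$. The subgroup
$1+X^2k[X]/(X^{p+1})$ is elementary abelian, so it contains a complement to the
kernel. Factoring out such a complement gives an extension of $k$ by $k$. It
has the stated $p$-th powers, because $(1+xX)^p=1+x^pX^p$. Let $c_0$ be a
normalized cocycle for it.

Thus $c_1$ differs from the inflation of $c_0$ by the coboundary of a function
$\phi$ on $1+\I(kC_p)$ with $\phi(1)=0$. The function $\phi\circ\lambda_*$ is
$H$-invariant. Shifting the second coordinate by it replaces the term
$c_1(\lambda_*b,\lambda_*b')$ by $c_0(\lambda\ell b,\lambda\ell b')$, and does
not alter the formula for the action. In the new coordinates
$(1+\I(B)^2)\times\{0\}$ is a normal subgroup of the preimage of $(1+\I(B))H$.
The quotient by it is the required extension.
\end{proof}

\subsection{The Frobenius twist}
We prove Theorem~\ref{thmB} in a form that allows two different groups.

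\begin{theorem}\label{thm:main}
Let $T\lhd H$ be elementary abelian with $C_H(T)=T$, and let
$\alpha:\Fp P\to\Fp H$ be an isomorphism. There are an isomorphism
$\beta:P\to H$ and an element $y\in H$ with $[y,H]\le T$ such that
$\alpha^*=\beta^*$ in degree $1$ and \eqref{eq:main} holds.
\end{theorem}
\begin{proof}
Take a $T$-model (Corollary~\ref{cor:Tmodel}) and let $\bar f$ be its composite
with the map to $\cH\rtimes\langle\varphi\rangle$. Then
$\alpha^*\xi=(\bar f|_P)^*\xi_k$ by Lemma~\ref{lem:Hk}. Write
$\bar f(\varphi)=ay\varphi$ with $a\in T_k$ and $y\in H$. By the
Lang--Steinberg theorem the map $1-y\varphi$ is surjective on $T_k$, so after
conjugating the model we may assume $\bar f(\varphi)=y\varphi$.

Now $\bar f(P)$ lies in the centralizer $\cH^{y\varphi}$ and maps onto $H/T$.
Hence $[y,H]\le T$. The semilinear map $y\varphi$ has at most $|T|$ fixed
vectors in $T_k$, so $|\cH^{y\varphi}|\le|H|$.

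\emph{Step 1: the isomorphism $\beta$.} The map $d(h)=[y,h]$ is a $1$-cocycle
$H\to T$. Let $R=k[[Y]]$ act on $T_k$ with $1+Y$ acting as $y$; this action
commutes with that of $H$. Let $\varphi$ act on the coefficients of $R$, and
let $r\mapsto\bar r$ be the $k$-linear involution of $R$ that inverts $1+Y$.
For $u\in1+YR$ put
\[
d_u=\frac{u-1}{Y}\,d,\qquad \theta_u:H\to\cH,\quad \theta_u(h)=d_u(h)\,h .
\]
Since $d_u$ is a cocycle, $\theta_u$ is a homomorphism. It induces the identity
on $H/T$, and $\theta_u(t)=ut$ for $t\in T$, so it is injective. Directly from
the definitions,
\[
\Ad(y)\circ\theta_u=\theta_{(1+Y)u},\qquad
\varphi\circ\theta_u=\theta_{\varphi(u)} .
\]
Solving an Artin--Schreier equation for each coefficient in turn, we find
$u\in1+YR$ with $(1+Y)\varphi(u)=u$. The element $u\bar u$ is fixed by
$\varphi$ and by the involution, and so is its square root in $1+YR$. Dividing
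$u$ by this square root, we may assume $u\bar u=1$.

For this $u$ the map $\theta_u$ is an isomorphism of $H$ onto $\cH^{y\varphi}$.
Therefore $\bar f|_P=\theta_u\beta$ for a homomorphism $\beta:P\to H$. The
values of $d_u$ lie in $(T\cap[H,H])\otimes k$, which maps to zero in
$\I(kH)/\I(kH)^2$. So $\beta^*=\alpha^*$ in degree $1$. Consequently $\beta$ is
surjective, hence bijective.

\emph{Step 2: degree two.} Let $u=1+r$ be any element of $1+YR$ with
$u\bar u=1$, and let $r_1$ be the coefficient of $Y$ in $r$. Put
$\chi=\lambda\circ d=\chi_{\xi,y}$. It is a homomorphism, and
$\lambda\circ d_u=r_1\chi$, because $\lambda$ is $H$-invariant. Lift
$\theta_u(h)$ to $(d_u(h),0)\tilde h$. By Lemma~\ref{lem:Hk}, the class
$\theta_u^*\xi_k-\xi$ is represented by
\[
(g,h)\longmapsto\nu_g(d_u(h))+\tfrac12\omega\bigl(d_u(g),g\,d_u(h)\bigr)
+c_0\bigl(r_1\chi(g),r_1\chi(h)\bigr).
\]
A central extension of $\Fp$ by $k$ is determined by the $p$-th power of a lift
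of $1$, so the last term represents $r_1^p\,\fb(\chi)$. Next, the
$y$-invariance of $\omega$ gives $\omega(r'a,a')=\omega(a,\bar r'a')$ for
$r'\in R$, and $u\bar u=1$ gives $r\bar r=-(r+\bar r)$. So the sum of the first
two terms is
\[
\Psi(r)(g,h)=\nu_g\Bigl(\frac rY\,d(h)\Bigr)
-\frac12\,\omega\Bigl(d(g),\ \frac{r+\bar r}{Y\bar Y}\,g\,d(h)\Bigr).
\]
Since $r+\bar r\in Y^2R$ for \emph{every} $r\in YR$, this formula defines a
$k$-linear map $\Psi$ from $YR$ to the $2$-cochains of $H$. It vanishes on
$Y^nR$ for large $n$. Modulo coboundaries we have shown that
\begin{equation}\label{eq:Psi}
\theta_u^*\xi_k-\xi=\Psi(r)+r_1^p\,\fb(\chi)\qquad(u=1+r,\ u\bar u=1).
\end{equation}

Take $u=(1+Y)^j$ with $j\ge1$. Then $\theta_u$ is the inclusion of $H$ followed
by $\Ad(y^j)$, so the left side of \eqref{eq:Psi} is zero; and $r_1^p=r_1=j$.
Thus $\Psi(r)=-r_1\fb(\chi)$ modulo coboundaries for $r=(1+Y)^j-1$. These
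elements span $Yk[Y]$, so by linearity the same equality holds for all
$r\in YR$. Now \eqref{eq:Psi} becomes
\[
\theta_u^*\xi_k=\xi+(r_1^p-r_1)\,\fb(\chi).
\]
For the element $u$ of Step~1, the equation $(1+Y)\varphi(u)=u$ gives
$r_1^p-r_1=-1$. Hence
$\alpha^*\xi=\beta^*\theta_u^*\xi_k=\beta^*(\xi-\fb(\chi))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Take $P=H$ in Theorem~\ref{thm:main}. The last assertion holds because
$\beta^*\fb(\chi)=\fb(\chi\circ\beta)$ vanishes on $C(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $H$ has exponent $p$, let $T$ be a maximal abelian normal subgroup. In both
cases $T$ is elementary abelian and self-centralizing. For (1) it remains to
show that $\chi_{\xi,y}=0$ for every $\xi$ and every $y$ with $[y,H]\le T$.
Recall that $\lambda$ vanishes on $[T,H]$.

If $H=T\rtimes Q$, then $H/[T,H]=T/[T,H]\times Q$, and the component of $y$ in
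$Q$ is central in $Q$. So $[y,H]\le[T,H]$, and $\chi_{\xi,y}=0$.

Suppose that $H$ has exponent $p$, and let $h\in H$. The group
$L=\langle y,h\rangle$ has its derived subgroup in $T$, so it is metabelian. By
Meier-Wunderli's theorem $L_\xi$ has class at most $p$. Put
$c=[\tilde y,\tilde h]$ and $L_0=\langle c,\tilde y\rangle$. The $i$-th term of
the lower central series of $L_0$ lies in the $(i+1)$-st term of that of
$L_\xi$ for $i\ge2$, so $L_0$ has class less than $p$. Also
$[L_0,L_0]\le[T_\xi,H_\xi]$, which has exponent dividing $p$. Since
$c^{-1}\tilde y$ is conjugate to $\tilde y$ and $\tilde y^{\,p}$ is central,
the Hall--Petrescu formula gives
$\tilde y^{\,p}=(c^{-1}\tilde y)^p=c^{-p}\tilde y^{\,p}$. Thus $c^p=1$, and (1)
is proved.

For (2), note that $\beta^{-1}\alpha\in\UAut(\Fp H)$, and that
$\beta\in\IA(H)$ when $\alpha\in\UAut(\Fp H)$. For (3), an isomorphism of small
group rings gives $\alpha^*[G]=\iota_*[\Gt]$ by Lemma~\ref{lem:pairs}. By (1)
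we get $\beta^*[G]=\iota_*[\Gt]$, so the extensions are isomorphic.
\end{proof}

\section{Examples}\label{sec:examples}

The three parts of Theorem~\ref{thmC} are proved in
\S\S\ref{subsec:exp}--\ref{subsec:deg}.

\subsection{Fractional powers of an inner automorphism}\label{subsec:frac}
Fix $x\in k$ with $x-x^p=1$. For an element $z$ of a $p$-group and $a\in k$,
write $z^a=\sum_{i<p}\binom ai(z-1)^i$. If $z^p=1$, then
$z^az^{a'}=z^{a+a'}$ and $\varphi(z^a)=z^{a^p}$.

Let $y\in H$ be such that $[y,H]$ is central and elementary abelian, with basis
$z_1,\dots,z_n$. Write $[y,h]=\prod_iz_i^{\chi_i(h)}$, and put
\[
\theta(h)=h\prod_iz_i^{\,x\chi_i(h)} .
\]
This is a homomorphism $H\to1+\I(kH)$ with $\theta(h)\equiv h$ modulo
$\I(kH)^2$, so it defines an automorphism of $kH$. As $x^p=x-1$, we have
$\varphi(\theta(h))=y^{-1}\theta(h)y$. By the Lang--Steinberg theorem there is
$u\in1+\I(kH)$ with $u^{-1}\varphi(u)=y$. Then $u\theta(h)u^{-1}$ is fixed by
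$\varphi$ for every $h$. We obtain
\[
\alpha_y=\Ad(u)\circ\theta\in\UAut(\Fp H),\qquad \alpha_y^*=\theta^* .
\]

\subsection{Exponent $p^2$}\label{subsec:exp}
Let $D=\langle a\rangle\times\langle b\rangle\cong C_{p^3}\times C_{p^3}$, and
let $r=1+p\in(\Z/p^3)^\times$. Define two semidirect products
$D\rtimes\langle y\rangle$, with $y$ of order $p^2$:
\[
G:\ {}^ya=a^{r},\quad {}^yb=b^{r^{-1}};\qquad\qquad
\Gt:\ {}^ya=a^{r+p^2},\quad {}^yb=b^{r^{-1}+p^2}.
\]
Both have centre $A=\langle a^{p^2},b^{p^2}\rangle$, contained in the Frattini
subgroup. They have the same quotient $H=G/A=\Gt/A$, of order $p^6$, class $2$
and exponent $p^2$.

\emph{The groups are not isomorphic.} In either group the centralizer in $D$ of
$y$ has index $p^4$, and that of $y^p$ has index $p^2$. An abelian subgroup
$D'\ne D$ of index $p^2$ would satisfy $|D:D\cap D'|=|DD':D|$, and $DD'$ would
centralize $D\cap D'$. Neither $|DD':D|=p^2$ nor $|DD':D|=p$ is compatible with
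these indices. So $D$ is the only abelian subgroup of index $p^2$. All elements
of $G$ act on $D$ with determinant $1$, whereas $y\in\Gt$ acts with determinant
$1+2p^2\ne1$ in $\Z/p^3$.

\emph{We have $\alpha_y^*[G]=[\Gt]$.} Here $\alpha_y$ is formed with the basis
$a^p,b^{-p}$ of $[y,H]$. We compute in $k\otimes s(G,A)$. Let $g$ be $a$ or
$b$, and write ${}^yg=g^m$ in $G$, where $m\equiv1+\epsilon p\pmod{p^2}$ and
$\epsilon=\pm1$. Put $z=g^{\epsilon p}$, $v=z^p$ and $g'=gz^x$. Since $v-1$
annihilates the augmentation ideal,
\[
(z^x)^p=v^{x^p},\qquad {}^y(z^x)=(zv^\epsilon)^x=z^xv^{\epsilon x}.
\]
Therefore $g'^{\,p^2}=g^{p^2}=v^\epsilon$ and
\[
{}^yg'=g^mz^xv^{\epsilon x},\qquad g'^{\,m}=g^mz^xv^{\epsilon x^p},
\qquad\text{so}\qquad
{}^yg'=g'^{\,m}v^{\epsilon(x-x^p)}=g'^{\,m+p^2}.
\]
The elements $a',b',y$ thus satisfy the relations of $\Gt$. They define a
homomorphism $\Gt\to1+\I(k\otimes s(G,A))$ which covers $\theta$ and is the
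identity on $A$. Hence $\theta^*[G]=[\Gt]$, as claimed.

By Lemma~\ref{lem:pairs}, $s(G,A)\cong s(\Gt,A)$. If $\rho(\alpha_y)$ were
equal to $\rho(\beta)$ with $\beta\in\Aut(H)$, then $\beta^*[G]=[\Gt]$ and
$G\cong\Gt$. This proves Theorem~\ref{thmC}(a).

\begin{remark}[the Bockstein term is needed]\label{rem:term}
Let $H$, and through it $G$ and $\Gt$, act on $T_0=\Hom(H,\Fp)\oplus\Fp$ by
$h(\psi,j)=(\psi,j+\psi(h))$. Denote the three semidirect products by $H^+$,
$G^+$ and $\Gt^+$. Then $H^+$ has class $2$ and exponent $p^2$, and
$T_0\times\Phi(H)$ is a self-centralizing elementary abelian normal subgroup of
it. Form $\theta$ for $H^+$ by adding a generator of the summand $\Fp$ to the
basis above. The projection $kH^+\to kH$ intertwines the two maps $\theta$, so
$\alpha_y^*[G^+]=[\Gt^+]$. But $G^+\not\cong\Gt^+$. Indeed an isomorphism would
preserve $A$, the subgroup generated by the $p^2$-th powers. The composite
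$G\to G^+\to\Gt^+\to\Gt$ would then be injective on $Z(G)=A$, hence an
isomorphism.
\end{remark}

\subsection{The commutator sector}\label{subsec:sector}
Let $G=\langle a,b\rangle\times\langle t\rangle$, where $c=[a,b]$ is central
and the only further relations are $a^{p^3}=b^{p^2}=c^{p^2}=t^p=1$. Put
$v=c^p$ and $H=G/\langle v\rangle$. In $s(G,\langle v\rangle)$ the unit
$u=1+a(c-1)^{p-1}$ commutes with $a$ and $t$, and
\[
u^p=1,\qquad {}^bu=u-ac^{-1}(c-1)^p=uv^{-1}.
\]
Its image in $\Fp H$ is therefore central and lies in $1+\I(\Fp H)^2$. So
$a\mapsto a$, $b\mapsto b$, $t\mapsto tu$ defines $\alpha\in\UAut(\Fp H)$.
Moreover $\alpha^*[G]=[\Gt]$, where
$\Gt=\langle a,b\rangle\rtimes\langle t\rangle$ with $[t,a]=1$ and $[t,b]=v$.

The image of $Z(G)=\langle a^{p^2},c,t\rangle$ in $H$ is elementary abelian.
The image of $Z(\Gt)$ is not, because it contains $ta^{-p}$, of order $p^2$.
Now an element $h\in Z(H)$ lifts to the centre of $H_\xi$ exactly when
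$\xi\in V^*$ kills the commutators of a lift of $h$ with the elements of $E$,
and these commutators lie in $C(V)$. If $\beta\in\Aut(H)$ agreed with $\alpha$
on $C(V)$, it would therefore map the second image onto the first, which is
impossible. This proves Theorem~\ref{thmC}(b).

\subsection{Degree three}\label{subsec:deg}
Let $H=\langle a,y\rangle$ be extraspecial of order $p^3$ and exponent $p$. Put
$z=[y,a]$ and $T=\langle a,z\rangle$. The automorphism $\theta$ of
\S\ref{subsec:frac} preserves $kT$, with $\theta(a)=az^x$ and $\theta(z)=z$.
Let $a^*,z^*$ be the dual basis of $\HH^1(T,\Fp)$. Then $\theta^*$ fixes $a^*$
and $\fb(a^*)$, while
\[
\theta^*z^*=z^*+x\,a^*,\qquad \theta^*\fb(z^*)=\fb(z^*)+x^p\,\fb(a^*).
\]
In degree $2$ these assertions are read off from the $p$-th powers of lifts of
$az^x$ and $z$ in the commutative small group rings, as in
\S\ref{subsec:exp}.

The class $a^*z^*$ is the restriction of some $\xi\in\HH^2(H,\Fp)$. Indeed it
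is represented by an alternating bilinear cocycle, which is invariant under
$y$, and $H=T\rtimes\langle y\rangle$. Since
$\fb(a^*z^*)=\fb(a^*)z^*-a^*\fb(z^*)$, we find
\[
\theta^*(a^*z^*)=a^*z^*,\qquad
\theta^*\fb(a^*z^*)=\fb(a^*z^*)+(x-x^p)\,a^*\fb(a^*).
\]
So $\alpha_y^*\fb(\xi)-\fb(\alpha_y^*\xi)$ restricts on $T$ to
$a^*\fb(a^*)\ne0$. Every automorphism of $H$ commutes with the Bockstein, and
Theorem~\ref{thmC}(c) follows.

\section{Open problems}\label{sec:open}

\begin{problem}[exponent $p^2$]
Describe $\rho(\Aut(\Fp H))$ for all $H$ of exponent $p^2$. Does every
automorphism of $\Fp H$ act on $C(V)$ as an automorphism of $H$? The base in
\S\ref{subsec:exp} is no counterexample through $\alpha_y$, and the base in
\S\ref{subsec:sector} has exponent $p^3$.
\end{problem}

\begin{problem}[the possible twists]
In Theorem~\ref{thmB}, which elements $y$ with $[y,H]\le T$ actually occur? By
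\S\ref{subsec:frac}, a fractional power $\alpha_y$ exists at least when $[y,H]$
is central. A full answer would determine $\rho(\Aut(\Fp H))$ for every group
covered by that theorem.
\end{problem}

\end{document}
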